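\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}

\title{Extracting an independent sample from a stationary\\
$\beta$-mixing or $\tau$-mixing process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We observe $n$ terms of a stationary process whose $\beta$- or $\tau$-mixing
coefficients are $O(k^{-1-\theta})$. Its marginal density $s$ is $\alpha$-H\"older and
bounded away from zero. We prove that, if $\alpha>1/2+1/\theta$, the data can be
transformed into a sample that is i.i.d.\ with density $s$, up to a vanishing error in
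total variation. Its size is at least $(1-\eps)n/\sigma^2$, where $\sigma^2$ is the
unknown factor by which dependence inflates variances. The smoothness condition is
necessary, and the size is optimal: for every bounded loss, the minimax risk over
processes with inflation at most $\sigma^2$ lies asymptotically between the minimax
risks for $(1\pm\eps)n/\sigma^2$ independent observations.
\end{abstract}

\section{Introduction}
Let $X_1,\dots,X_n$ be consecutive observations of a stationary process whose marginal
law has an unknown density $s$ on $[0,1]$. Nothing is known about the dependence, except
that it is weak. We ask how many independent observations these data are worth for
inference on $s$.

For independent data, penalized projection estimators satisfy oracle inequalities and
adapt to smoothness (Birg\'e \& Massart \cite{BM97}). Moreover, Nussbaum \cite{Nu96}
proved that the whole experiment is asymptotically equivalent, in Le Cam's sense, to a
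white noise model when $s$ is bounded below and has smoothness $\alpha>1/2$. This treats
all decision problems with bounded loss at once. The value $1/2$ is sharp
\cite{BZ98,RS18}.

For mixing data, the independent theory has been recovered one procedure at a time.
Viennet \cite{Vi97} and Comte \& Merlev\`ede \cite{CM02} studied projection estimators
and model selection under $\beta$-mixing. For coefficients of order $k^{-1-\theta}$,
Lerasle \cite{Le09} proved $L^2$ oracle inequalities under $\beta$-mixing with
$\theta>2$, and under the weaker $\tau$-mixing of Dedecker \& Prieur \cite{DP05} with
$\theta>5$. His penalties contain an unknown sum of mixing coefficients, which he later
removed by block resampling \cite{Le11}. Thresholding and other selection rules each
required a new analysis \cite{GW10,AJ17,BK17}.

The usual general reduction to independence is thinning, justified by Berbee's lemma
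\cite{Be79}. It keeps only $o(n^{(1+\theta)/(2+\theta)})$ observations under arithmetical
$\beta$-mixing, and $O(n/\log n)$ under geometrical $\beta$-mixing. Under $\tau$-mixing
it may not give even two nearly independent observations. Equivalence theorems are known
for structured dependent models, such as autoregressions, diffusions and Gaussian
sequences \cite{GN06,DR06,GNZ10}. They rest on an explicit likelihood, which is not
available here.

In this article we show that mixing data can be converted into independent data, and we
determine when and at what price.
\begin{itemize}
\item If $\alpha>1/2+1/\theta$, one randomized procedure turns every $\beta$-mixing or
$\tau$-mixing sample into an asymptotically i.i.d.\ sample from $s$. Its data-driven size
is at least $(1-\eps)n/\sigma^2$, where $\sigma^2$ is the variance inflation of the process.
\item If $\alpha\le1/2+1/\theta$, no valid procedure can guarantee a positive fraction of
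$n$, even when the data happen to be independent. The threshold is thus the same for
$\beta$ and for $\tau$.
\item Above the threshold, $n/\sigma^2$ is the exact minimax effective sample size,
simultaneously for all bounded losses.
\end{itemize}
The first result follows from a version of Nussbaum's theorem that needs no bound on
$\sigma^2$: the data yield a Gaussian observation of $s$ with a known covariance, which
is essentially no larger than the covariance of the empirical measure. As far as we
know, these results are new. A parametric ancestor of the last one is the efficiency of
empirical averages for Markov chains \cite{GW95}.

The proof uses the block coupling of \cite{Vi97,DP05,Le09}, and it has two further
ingredients. One is a deviation bound for the histogram of a $\tau$-mixing block, which
gives the sharp threshold. It combines a Calder\'on--Zygmund stopping argument with a
randomly shifted dyadic grid, a standard device for transport distances \cite{IT03}. The
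other is a randomization that Gaussianizes a sum of independent vectors. It uses
Lindeberg's method with completed quadratic variation, as in Bolthausen \cite{Bo82}, and
multipliers that match moments, as in the wild bootstrap \cite{Ma93}. Signed kernels
are used for other reductions between models in \cite{LBP24}.

Section 2 fixes the framework. Sections 3 and 4 state the results for $\beta$-mixing and
$\tau$-mixing processes, and Section 5 compares minimax risks. The proofs are in
Section 6, and the auxiliary results are in the Appendix.

\section{Preliminaries}
\subsection{Notation}
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ for the inner product and the norm
of $L^2[0,1]$, and $|\cdot|$ for Euclidean norms and lengths of intervals. Symmetric
matrices are ordered as quadratic forms. For $\alpha>0$ and $r=\lceil\alpha\rceil-1$, let
$\|s\|_{C^\alpha}$ be the sum of $\max_{j\le r}\|s^{(j)}\|_\infty$ and the H\"older
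constant of order $\alpha-r$ of $s^{(r)}$. Fix $0<c_0<1<M$ and put
$$\Sc=\{\text{densities }s\text{ on }[0,1]:\ s\ge c_0,\ \|s\|_{C^\alpha}\le M\}.$$
Limits are taken as $n\to\infty$ and are \emph{uniform over the class of processes under
consideration}. Constants $C$ may change from line to line.

\subsection{Some measures of dependence}
\subsubsection{Definitions and assumptions}
Let $(X_i)_{i\in\mathbb Z}$ be stationary with values in $[0,1]$, and let
$\mathcal F_0=\sigma(X_i,i\le0)$. The coefficient $\beta_k$ is the expected total
variation distance between the law of $(X_i)_{i\ge k}$ given $\mathcal F_0$ and its
unconditional law. We set $\beta_0=1$. With $W_1$ the Wasserstein distance for the
$\ell^1$ norm, let
$$\tau_k=\sup_{l\ge1}\ \sup_{k\le i_1<\dots<i_l}\frac1l\,
\E\,W_1\big(\mathcal L(X_{i_1},\dots,X_{i_l}\mid\mathcal F_0),
\mathcal L(X_{i_1},\dots,X_{i_l})\big).$$
Fix $\theta>0$ and $C_0>0$. Let $\Q_\beta$ be the class of stationary processes with
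marginal density $s\in\Sc$ and $\beta_k\le C_0(1+k)^{-1-\theta}$ for all $k\ge1$. Define
$\Q_\tau$ in the same way. Since $\tau_k\le\beta_k$, we have $\Q_\beta\subset\Q_\tau$.

Let $\Gamma_q(f)=q^{-1}\Var(\sum_{i\le q}f(X_i))$. The \emph{variance inflation} of the
process is
$$\sigma^2=\sup_{q\ge1}\ \sup_f\frac{\Gamma_q(f)}{\Var f(X_0)}\in[1,\infty],$$
where $f$ ranges over the nonconstant functions in $L^2$. Let $\sigma_n^2\le\sigma^2$ be
the same supremum restricted to $q\le n$ and to step functions whose steps have length at
least $1/n$.

\subsubsection{Coupling}
We use the following result of \cite{DP05}, in the form given in \cite[Section 6.3,
Claim 1]{Le09}. Let $I_1,\dots,I_p$ be blocks of $t$ consecutive integers, separated by
gaps of at least $g$ integers. On an enlarged probability space there are independent
vectors $(X_i^*)_{i\in I_l}$, each distributed as $(X_1,\dots,X_t)$, such that
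\begin{equation}\label{coup}
\E\sum_{i\in I_l}|X_i-X_i^*|\le t\,\tau_g,\qquad l=1,\dots,p.
\end{equation}

\subsubsection{Examples}
Independent data have $\sigma^2=1$. If the maximal correlations $\rho_k$ between $X_0$
and $X_k$ are summable, then $\sigma^2\le1+2\sum_{k\ge1}\rho_k$. For a reversible Markov
chain whose spectrum on centered functions has supremum $\lambda\in[0,1)$, we have
$\sigma^2=(1+\lambda)/(1-\lambda)$. The chain $X_k=(X_{k-1}+e_k)/2$, with fair Bernoulli
innovations, has $\tau_k\le2^{-k}$ and is not $\beta$-mixing \cite{An84,DP05}. Any two
of its terms have a singular joint law.

\subsection{Randomizations and extractors}
A \emph{randomization} is a Markov kernel applied to $(X_1,\dots,X_n)$. It may depend on
$n,\alpha,\theta,c_0,M$ and on a tolerance $\eps$, but not on the process. Suppose that
it outputs a pair $(\Xi,Y)$. We say that \emph{$Y$ has asymptotically the law
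$\mathcal L_{s,\Xi}$ given $\Xi$} if
$$\E\,\big\|\mathcal L(Y\mid\Xi)-\mathcal L_{s,\Xi}\big\|_{TV}\to0.$$
An \emph{extractor} for a class $\Q$ is a sequence of randomizations that output an
integer $\hat m\ge0$ and points $Y_1,\dots,Y_{\hat m}$ which, given $\hat m$, are
asymptotically i.i.d.\ with density $s$, uniformly over $\Q$.

\section{Results for $\beta$-mixing processes}
\begin{theo}\label{betathm}
\textup{(i)} If $\alpha>1/2+1/\theta$, then for every $\eps\in(0,1)$ there is an
extractor for $\Q_\beta$ such that $\p(\hat m\ge(1-\eps)n/\sigma_n^2)\to1$.

\textup{(ii)} If $\alpha\le1/2+1/\theta$ and $c>0$, then no extractor for $\Q_\beta$
satisfies $\p(\hat m\ge cn)\to1$ uniformly over the i.i.d.\ sequences with density in $\Sc$.
\end{theo}

\noindent\textbf{Remark.} Any procedure for independent data can be run on the extracted
sample. Oracle inequalities in probability, levels and powers of tests, and coverage of
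confidence sets are preserved up to $o(1)$, with $n$ replaced by $\hat m$. No mixing
coefficient enters the tuning. On the other hand, total variation does not control
unbounded losses, and the $L^2$ results of \cite{Le09} also cover rough or unbounded
densities. Those results are therefore not special cases of ours.

\medskip\noindent\textbf{Remark.} For the geometrical class
$\beta_k\le C_0e^{-\theta k}$, part (i) applies as soon as $\alpha>1/2$. We show in
Section 6.2 that (ii) then holds for $\alpha\le1/2$. The threshold is exactly Nussbaum's.

\medskip
The inflation may be large because of a small part of $[0,1]$. The next result confines
the loss to that part.

\begin{prop}\label{profile}
If $\alpha>1/2+1/\theta$, there is a randomization that outputs a step function $\hat v$
and a process $Y$ with the following properties over $\Q_\beta$. Given $\hat v$, the
process $Y$ has asymptotically the law of
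$$dY(x)=s(x)\,dx+\sqrt{\hat v(x)/n}\,dW(x),$$
and $\p(\int_0^1\hat v\le C_\alpha\sum_{k\ge0}\beta_k)\to1$, where $C_\alpha$ depends on
$\alpha$ only.
\end{prop}

The sum $\sum_k\beta_k$ is the constant in the penalties of \cite{CM02,Le09}. Here it
bounds the average noise level of a Gaussian experiment.

\section{Results for $\tau$-mixing sequences}
\subsection{Reduction to a Gaussian experiment}
\begin{theo}\label{gauss}
Let $\alpha>1/2+1/\theta$ and $0<\eps<1/10$. There are $\gamma>0$, integers
$q\le n^{1-\gamma}$ and a randomization with the following properties over $\Q_\tau$. It
outputs a process $(Y(f))_{f\in L^2}$ and a triple $\Xi$, made of a partition of $[0,1]$
into intervals of length $o(1)$ (the cells), a linear operator $\Psi$ and a bounded
quadratic form $\hat H\ge\eps\|\cdot\|_2^2$.
\begin{enumerate}
\item Given $\Xi$, $Y$ is asymptotically the Gaussian process with mean
$\langle s,f\rangle$ and variance $\hat H(f)/n$.
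\item With probability tending to one, for all $f\in L^2$,
\begin{equation}\label{Hbound}
\hat H(f)\le(1+6\eps)\,\Gamma_q(\Psi f)+5\eps\|f\|_2^2.
\end{equation}
\item $\Psi f$ is a step function with steps of length at least $1/n$, and on each cell $I$
\begin{equation}\label{Psi}
\int_I(\Psi f)^2\le(1+o(1))\int_If^2,\qquad
\sup_I(\Psi f)^2\le\frac{C_\alpha}{|I|}\int_If^2.
\end{equation}
\end{enumerate}
\end{theo}

The operator $\Psi$ is a discretization. For $\alpha\le1$ it averages $f$ over each cell.

\subsection{Reduction to independent data}
\begin{theo}\label{tauthm}
If $\alpha>1/2+1/\theta$, then for every $\eps\in(0,1)$ there is an extractor for
$\Q_\tau$ such that
$$\p\big(\hat m\ge(1-\eps)\,n/\sigma_n^2\big)\to1.$$
\end{theo}

\noindent\textbf{Remark.} Since $\Q_\beta\subset\Q_\tau$, this contains
Theorem~\ref{betathm}(i), and Theorem~\ref{betathm}(ii) shows that its condition is
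necessary. For Lipschitz densities the condition is $\theta>2$. Every $\theta>0$ is
allowed when $s$ is smooth enough.

\section{Minimax results}
Let $\ell_n(s,\cdot)$ be any loss functions with values in $[0,1]$, on any measurable
action spaces. Let $\mathcal R_n(\Q)$ be the minimax risk for $\ell_n$ over a class $\Q$,
among randomized rules based on $X_1,\dots,X_n$. Let $\mathcal R_n^{\rm iid}(m)$ be the
minimax risk for $\ell_n$ over $\Sc$, based on $\lfloor m\rfloor$ independent observations.

\begin{theo}\label{minimax}
Let $\alpha>1/2+1/\theta$ and $1\le\bar\sigma^2<\infty$, and let $C_0$ be large enough in
terms of $\bar\sigma^2$ and $\theta$. Let $\Q$ be the set of processes in $\Q_\beta$, or
in $\Q_\tau$, with $\sigma^2\le\bar\sigma^2$. For every $\eps\in(0,1)$,
$$\mathcal R_n^{\rm iid}\Big(\frac{(1+\eps)n}{\bar\sigma^2}\Big)-o(1)\ \le\
\mathcal R_n(\Q)\ \le\
\mathcal R_n^{\rm iid}\Big(\frac{(1-\eps)n}{\bar\sigma^2}\Big)+o(1),$$
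where the terms $o(1)$ do not depend on the losses.
\end{theo}

\noindent\textbf{Remark.} The theorem covers estimation in any metric, functionals, tests
and confidence sets. It covers adaptation too, since the loss may be normalized by a rate
depending on $s$. It is a worst-case statement. For a given process and a given loss,
Theorem~\ref{gauss} may retain more information than the extracted sample.

\section{Proofs}
The facts (W1)--(W4) on Gaussian experiments are stated in Section 7.1.

\subsection{Proof of the minimax result}
The upper bound follows from Theorem~\ref{tauthm}, by applying a rule for independent
data to the first extracted points. The lower bound is trivial for $\bar\sigma^2=1$.
Otherwise, we simulate a process of $\Q$ from independent data.

Let $r=\lfloor\bar\sigma^2\rfloor+1$ and let $v\in[(1+\bar\sigma^2)/2,\bar\sigma^2)$.
Define $w_1,w_r>0$ by $w_1+w_r=1$ and $w_1+rw_r=v$. For $s,\tilde s\in\Sc$ with
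$\delta=\|s-\tilde s\|_\infty$ small, consider the densities
$$s_j=\tilde s+(j/v)(s-\tilde s),\qquad j\in\{1,r\}.$$
Cut $\mathbb Z$ into runs by a stationary renewal process whose runs have length
$j\in\{1,r\}$ with probability proportional to $w_j/j$. On each run of length $j$, let
$X$ be constant and equal to an independent draw from $s_j$. The marginal density is
$w_1s_1+w_rs_r=s$.

The length $j(i)$ of the run containing $i$, together with the position of $i$ in it,
forms a finite Markov chain. It satisfies Doeblin's condition with constants depending
only on $\bar\sigma^2$. Hence $X$ is geometrically $\beta$-mixing, and belongs to
$\Q_\beta$ for $C_0$ large. If $\langle s,f\rangle=0$, conditioning on the runs gives
$$\Gamma_q(f)\le\sum_jjw_j\int f^2s_j
+\frac1q\Var\sum_{i\le q}\langle s_{j(i)}-s,f\rangle\le(v+C\delta)\int f^2s.$$
So $X\in\Q$ when $\delta$ is small enough.

Let $N_j=\lceil(1+\eps')nw_j/j\rceil$ and $n_j=N_j(j/v)^2$. Then
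$n_1+n_r=(1+\eps')n/v+O(1)$. Choose $v$ close to $\bar\sigma^2$ and $\eps'$ small. By
(W1) and (W2), an i.i.d.\ sample of size $\lfloor(1+\eps)n/\bar\sigma^2\rfloor$ yields,
up to $o(1)$, three independent processes $Y_0,Y_1,Y_r$ of the form (\ref{wn}), with
sizes $\eps'n$, $n_1$ and $n_r$. By (W3), $Y_0$ gives $\tilde s\in\Sc$ with
$\delta=o_P(n^{-1/4})$. The process
$$2\sqrt{\tilde s}\,dx+(j/v)\big(dY_j-2\sqrt{\tilde s}\,dx\big)$$
has noise level $N_j^{-1/2}$ and drift $2\sqrt{s_j}+O(\delta^2)$. By (W4), and (W1) for a
larger H\"older ball, it yields $N_j$ independent draws from $s_j$, up to $o_P(1)$.

With probability tending to one, at most $N_j$ runs of length $j$ meet $\{1,\dots,n\}$.
Given $\tilde s$, we have thus simulated $n$ terms of a process of $\Q$ with marginal
$s$, up to $o_P(1)$. Every rule for $\Q$ therefore gives a rule for the independent
sample whose maximal risk is larger by at most $o(1)$. \qed

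\subsection{Proof of Theorem \ref{betathm}}
Only (ii) has to be proved. An extractor must transmit a smooth perturbation of the
uniform density. It must also erase a sparse perturbation that can be explained by a
rare regime of the process. We show that it cannot respond differently to the two.

Suppose that such an extractor exists, with $c\le1$, and let $m=\lfloor cn\rfloor$. Let
$Y$ consist of its first $m$ points if $\hat m\ge m$, and of $m$ fresh uniform points
otherwise. Then $Y$ is within $o(1)$ of an i.i.d.\ sample from the marginal in two cases:
for i.i.d.\ data with density in $\Sc$, and for processes in $\Q_\beta$ with uniform
marginal.

Fix $a\in(0,1)$ and $\kappa\ge1$. The constants $C$ below depend on neither. Let
$$D=\lfloor c_1(n/a^2)^{\theta/(\theta+2)}\rfloor,$$
so that $D=o(n)$. Let $\chi\not\equiv0$ be smooth, with $0\le\chi\le1$ and support in
$(0,1)$. For $j\le D$ put $\chi_j(x)=\chi(Dx-j+1)$ and
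$\psi_j=\sqrt D(\chi_j-\int\chi_j)$. For $u\in\R^D$ put
$$f_u=\sum_ju_j\psi_j,\qquad s_u=1+af_u/\sqrt n .$$
Note that $\|f_u\|_2\le|u|$. We draw $u$ independently of the data, with i.i.d.\ centered
coordinates of variance $1/D$, in one of two ways:
$$\text{dense: }u_j=\pm D^{-1/2};\qquad
\text{sparse: }u_j=\frac{\pi-B_j}{\sqrt{D\pi(1-\pi)}},\quad
B_j\sim\text{Bernoulli}(\pi),\ \pi=\kappa/D.$$
In both cases $s_u$ is a density for $n$ large. In the dense case,
$\|s_u-1\|_{C^\alpha}\le Can^{-1/2}D^\alpha$. Since $\alpha\le(\theta+2)/(2\theta)$, we
can fix $c_1$, independently of $a$, so that $s_u\in\Sc$ for $n$ large.

Let $\E_0$ refer to i.i.d.\ uniform data. Under this law, couple $Y$ with an exactly
uniform sample $Y'$ so that $\p(Y\ne Y')\to0$. Define
$$x_j=n^{-1/2}\sum_{i\le n}\psi_j(X_i),\qquad y_j=m^{-1/2}\sum_{i\le m}\psi_j(Y_i'),
\qquad \mathcal I=\E_0\big[(u\cdot x)\sin(u\cdot y)\big].$$
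The expectation includes $u$, so $\mathcal I$ takes two values, $\mathcal I_{\rm dense}$
and $\mathcal I_{\rm sparse}$.

Let $F_u=\sin(m^{-1/2}\sum_if_u(Y_i))$. Let $\Delta(u)$ be the change in the expectation
of $F_u$ when the i.i.d.\ data have density $s_u$ instead of $1$. The likelihood ratio
$L_u=\prod_is_u(X_i)$ satisfies, for fixed $u$ and $z=a^2\|f_u\|_2^2$,
\begin{equation}\label{LR}
\E_0|L_u-1-a\,u\cdot x|\le3z\le3a^2|u|^2.
\end{equation}
Indeed, the second moment of the variable on the left is $(1+z/n)^n-1-z\le z^2$ if
$z\le1$, and its first absolute moment is at most $2+\sqrt z$ in all cases. Averaging
over $u$, we get
\begin{equation}\label{resp}
\E\Delta(u)=a\,\mathcal I+O(a^2)+o(1),
\end{equation}
where the replacement of $Y$ by $Y'$ is justified by the Cauchy--Schwarz inequality.

\medskip\noindent\textbf{Claim 1.} \emph{There is $c_2>0$, independent of $a$ and
$\kappa$, such that $\mathcal I_{\rm dense}\ge c_2-Ca-o(1)$.}

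\begin{proof}
Since $s_u\in\Sc$, we may compute $\Delta(u)$, up to $o(1)$, as if $Y$ were i.i.d.\ from
the marginal. Applying (\ref{LR}) to a sample of size $m$ gives
$$\E\Delta(u)=a\sqrt{m/n}\ \E_0[(u\cdot y)\sin(u\cdot y)]+O(a^2)+o(1).$$
Here $|f_u|\le2$ and $\|f_u\|_2^2\to\int\chi^2$ in probability. By the central limit
theorem, the last expectation tends to $(\int\chi^2)\exp(-\frac12\int\chi^2)>0$. Compare
with (\ref{resp}).
\end{proof}

\noindent\textbf{Claim 2.} $|\mathcal I_{\rm sparse}|\le Ca\kappa+o(1)$.

\begin{proof}
Since $\sqrt D\,u_j\le\sqrt{2\pi}$ and
$-D^{-1/2}\sum_ju_j\le\sqrt{2\pi}\sum_jB_j/\kappa$, we have
$$s_u\le1+\eta,\qquad \eta=a\sqrt{2\pi/n}\,\Big(1+\sum_jB_j/\kappa\Big).$$
Moreover $\eta\to0$ uniformly in $u$. Let
$T=\lfloor(C_0/2\eta)^{1/(1+\theta)}\rfloor$. Let $e_i$ be i.i.d.\ Bernoulli variables
with parameter $\rho$, where $(1-\rho)^T=1/(1+\eta)$, so that $\rho\le\eta/T$. Put
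$H_i=\max(e_i,\dots,e_{i+T-1})$. Given $H$, draw the $X_i$ independently, with density
$s_u$ if $H_i=0$ and with density $(1+\eta-s_u)/\eta$ if $H_i=1$.

This process is stationary with uniform marginal, and $\beta_k=0$ for $k\ge T$. For
$k<T$, the past and the future share only $e_k,\dots,e_{T-1}$. Replacing these by
independent copies in the future gives $\beta_k\le2\eta\le C_0(1+k)^{-1-\theta}$. So the
process is in $\Q_\beta$, and it makes $Y$ asymptotically uniform.

Except with probability $(n+T)\rho\le\eta+n\eta/T$, we have $H_1=\dots=H_n=0$, and the
data are then i.i.d.\ from $s_u$. Hence
$$\E|\Delta(u)|\le Cn\,\E\eta^{(2+\theta)/(1+\theta)}+o(1)
\le Cn\Big(\frac{a^2\kappa}{nD}\Big)^{\frac{2+\theta}{2+2\theta}}+o(1)
\le Ca^2\kappa+o(1).$$
We used $\E(1+\sum_jB_j/\kappa)^2\le5$ and the value of $D$. Compare with (\ref{resp}).
\end{proof}

\noindent\textbf{Claim 3.}
$|\mathcal I_{\rm dense}-\mathcal I_{\rm sparse}|\le C\kappa^{-1/2}$ \emph{for $n$ large.}

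\begin{proof}
Replace the dense coordinates by the sparse ones, one at a time. Their first two moments
agree. The third derivative of $(u\cdot x)\sin(u\cdot y)$ in $u_j$ is bounded by
$3|x_j|y_j^2+|u\cdot x||y_j|^3$. We have $\E_0x_j^2\le1$, and $\E_0y_j^6\le C$ by
Rosenthal's inequality, since $D\le m$. If $u'$ is a hybrid vector with its $j$th
coordinate set to zero, then $\E_0(u'\cdot x)^2\le1$. Finally
$|u_j|\le2\kappa^{-1/2}$ under both laws. By Taylor's formula, the $j$th replacement
costs at most $C\kappa^{-1/2}/D$.
\end{proof}

\noindent\textbf{Conclusion of the proof.} The claims give
$c_2\le C(a\kappa+\kappa^{-1/2})$. This is false when $\kappa$ is large and then $a$ is
small.

For the geometrical class and $\alpha\le1/2$, take instead $D=m$ and
$T=\lceil\theta^{-1}\log(C_0/2\eta)\rceil$. For $a$ small, $s_u$ is still a density, and
it lies in $\Sc$ in the dense case. Now $n\eta$ is bounded in probability, so
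$\eta+n\eta/T\to0$ in probability, and the same contradiction follows. \qed

\subsection{Proof of Theorem \ref{gauss}}
The assumption on $\alpha$ reads $1/(\theta+2)<1/2-1/(4\alpha)$. We can therefore fix
positive integers $N$ and $h$ with
\begin{equation}\label{param}
(h-1)(\theta+2)\ge N,\qquad 2\alpha(N-2h-4)>N.
\end{equation}
Set
$$R=\lfloor n^{1/N}\rfloor,\qquad q=R^{2h},\qquad g=R^{2h-1},\qquad
p=\lfloor n/(q+g)\rfloor,$$
and let $D=2^J$ be the largest power of two not exceeding $nR^{-2h-4}$. Then $pq/n\to1$
and $n(J/D)^{2\alpha}\to0$. The letter $\Lambda$ stands for quantities bounded by a fixed
power of $\log n$.

Draw $U$ uniformly on $[0,1]$, independently of everything else. Let $\mathcal D$ be the
family of dyadic subintervals of the root $[-U,2-U)$ of lengths $2^{-j}$, $0\le j\le J$.
For a signed measure $S$ and points $x,x'\in[0,1]$, define
$$\|S\|^2=\sum_{I\in\mathcal D}S(I)^2,\qquad
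d_U(x,x')=\sum_{I\in\mathcal D}|I|\,|1_I(x)-1_I(x')|.$$
Level $j$ separates $x$ from $x'$ with probability at most $2^j|x-x'|$. Hence
\begin{equation}\label{tree}
\E\,d_U(x,x')\le2(J+1)|x-x'|.
\end{equation}
Let $P$ be the law with density $s$. Moving points slightly can change a fine histogram
a great deal. The first claim shows that its \emph{norm} is nevertheless stable.

\medskip\noindent\textbf{Claim 1.} \emph{Let $S=\sum_{i\le t}\delta_{x_i}-tP$ and
$S^*=\sum_{i\le t}\delta_{x_i^*}-tP$, with $x_i,x_i^*\in[0,1]$. Then}
$$\|S\|^2\le50(J+1)\Big(\|S^*\|^2+tM\sum_{i\le t}d_U(x_i,x_i^*)\Big).$$

\begin{proof}
Let $c_I=tM|I|$. The negative part of $S$ has mass at most $c_I$ on $I$. Fix a level $j$,
and consider the maximal intervals $I$ of level at most $j$ with $S(I)>c_I$. The parent
of such an interval has mass at most $2c_I$; this includes the root, whose mass is zero.
So $S(I)\le3c_I$ and $|S|(I)\le5c_I$. The intervals of level $j$ inside $I$ therefore
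contribute at most $25c_I^2=25\min(S(I)^2,c_I^2)$ to $\|S\|^2$. Every other interval $I'$
of level $j$ has $|S(I')|\le c_{I'}$. Summing over $j$,
$$\|S\|^2\le25(J+1)\sum_{I\in\mathcal D}\min(S(I)^2,c_I^2).$$
To conclude, use $\min(S(I)^2,c_I^2)\le2S^*(I)^2+2c_I|S(I)-S^*(I)|$.
\end{proof}

\noindent\textbf{Claim 2.} \emph{Let $S_t=\sum_{i\le t}\delta_{X_i}-tP$ and $y=R^{h+1}$.
Uniformly for $U$ in a set of probability $1-o(1)$,}
$$\frac p{y^2}\,\E\big[\|S_q\|^21_{\|S_q\|>2y}\,\big|\,U\big]\to0.$$

\begin{proof}
Let $t\in\{1,R,\dots,R^{2h-1}\}$. Cut $\{1,\dots,Rt\}$ into $R$ blocks of length $t$, and
apply (\ref{coup}) separately to the odd and the even blocks. By (\ref{tree}) and
Markov's inequality, with probability $1-o(1)$ the shift $U$ satisfies
$$\E\Big[\sum_{i\le Rt}d_U(X_i,X_i^*)\,\Big|\,U\Big]\le J^2Rt^{-\theta}$$
for these $2h$ values of $t$. Fix such a $U$. By Claim 1,
\begin{equation}\label{rec}
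\|S_{Rt}\|\le\lambda\big(\|S^{\rm odd}\|+\|S^{\rm even}\|+W\big),\qquad
\E W^2\le\Lambda R^2t^{1-\theta},
\end{equation}
where $\lambda=\sqrt{50(J+1)}$, and each of $S^{\rm odd}$ and $S^{\rm even}$ is a sum of
at most $R$ independent copies of $S_t$.

We first bound the variance $v(t)=\E\|S_t\|^2$. We have $v(1)\le J+1$, and (\ref{rec})
gives $v(Rt)/(Rt)\le\Lambda(v(t)/t+R)$. The number of steps is fixed, so
$v(t)\le\Lambda Rt$. In particular, $Rv(t)\le\Lambda R^{2h+1}$ for $t\le R^{2h-1}$.

We now treat the tails. For $t=R^h,\dots,R^{2h}$, define $y_{R^h}=R^{h+3/4}$,
$y_{Rt}=2\lambda y_t\log^2n$, and
$$e(t)=\E(\|S_t\|-y_t)_+^2 .$$
Since $\|S_t\|\le2t\sqrt{J+1}$, we have $e(R^h)=0$ for $n$ large. Also $Rv(t)\le y_t^2$
for $t<q$, and $y_q\le y$.

Write each summand of $S^{\rm odd}$ as $B_l+H_l$, where $B_l$ is its radial projection on
the ball of radius $y_t$. The summands are centered, so
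$$S^{\rm odd}=\sum_l(B_l-\E B_l)+\sum_l(H_l-\E H_l).$$
The second sum has expected squared norm at most $Re(t)$. The first has terms bounded by
$2y_t$ and total variance at most $y_t^2$. By (\ref{bern}), the excess of its norm over
$y_t\log^2n$ has a second moment smaller than any power of $n$. The same holds for
$S^{\rm even}$. Thus (\ref{rec}) gives
$$\frac{e(Rt)}{Rt}\le\Lambda\Big(\frac{e(t)}t+Rt^{-\theta}\Big),\qquad\text{whence}\qquad
e(q)\le\Lambda\,qR^{1-h\theta}.$$
The quantity in the claim is at most
$4pe(q)/y^2\le\Lambda R^{N-1-h(\theta+2)}$, which tends to zero by (\ref{param}).
\end{proof}

Take the traces on $[0,1]$ of the intervals of level $J$, and merge the first and the
last with their neighbours. Call the resulting intervals \emph{bins}. Their lengths lie
in $[1/D,2/D]$. Let $\Pi$ be the orthogonal projection on the functions constant on bins.
We identify these functions with vectors through the basis $|B|^{-1/2}1_B$.

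\medskip\noindent\textbf{Claim 3.} \emph{A randomization outputs $(U,\hat G,\zeta)$ such
that $\zeta$ is asymptotically $\mathcal N(\sqrt n\,\Pi s,\hat G)$ given $(U,\hat G)$.
With probability tending to one, $\hat G(f)\le(1+6\eps)\Gamma_q(f)+3\eps\|f\|_2^2$ for all
$f$ constant on bins.}

\begin{proof}
Take $p$ blocks $I_l\subset\{1,\dots,n\}$ of length $q$, separated by gaps of length $g$.
Apply the kernel of Lemma~\ref{factory} to the vectors
$$\xi_l=\frac{\sqrt n}{pq}\Big(\sum_{i\in I_l}|B|^{-1/2}1_B(X_i)\Big)_B,\qquad l\le p.$$
To analyse the result, we change these vectors twice, each time on an event of
probability $o(1)$.

First replace the $X_i$ by the variables $X_i^*$ of (\ref{coup}). By (\ref{param}), the
probability that some point changes bin is at most
$$nD\tau_g\le CR^{2N-2h-4-(2h-1)(1+\theta)}\to0.$$
Given $U$, the $\xi_l$ are now i.i.d. Their mean $\mu$ and covariance $\Sigma$ satisfy
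$p\mu=\sqrt n\,\Pi s$ and $p\Sigma=(n/pq)\Gamma_q$ on functions constant on bins. If
$S^{(l)}$ is the copy of $S_q$ built on block $l$, then
$$|\xi_l-\mu|\le C\sqrt{D/n}\,\|S^{(l)}\|\le C\|S^{(l)}\|/(Ry).$$

Next replace $\xi_l$ by $\mu$ whenever $\|S^{(l)}\|>2y$. By Claim 2, with probability
$1-o(1)$ no vector changes, and the new mean $\mu'$ satisfies $p|\mu'-\mu|\to0$. The new
covariance is at most $\Sigma$, and $|\xi_l-\mu'|\le C/R\le n^{-1/(2N)}$. So
Lemma~\ref{factory} applies. Since $\hat G\ge\eps I$, replacing the mean $p\mu'$ by $p\mu$
costs $o(1)$, by (W4).
\end{proof}

\noindent\textbf{Conclusion of the proof.} Group the bins into cells of between $J$ and
$2J$ consecutive bins. Let $\mathcal V$ be the space of functions that are polynomials of
degree less than $\alpha$ on each cell, and let $\Pi_{\mathcal V}$ be the orthogonal
projection on it. For $f\in\mathcal V$, Poincar\'e's inequality on bins and the
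equivalence of norms on polynomials give
$$\|f-\Pi f\|_2\le(2/D)\|f'\|_2\le(C/J)\|f\|_2 .$$
The self-adjoint operator $A=\Pi_{\mathcal V}\Pi$ on $\mathcal V$ is thus within $C/J$ of
the identity. Let $L=A^{-1}\Pi_{\mathcal V}$. It is self-adjoint, acts cell by cell, has
norm at most $1+o(1)$, and satisfies $L\Pi f=f$ on $\mathcal V$. By Taylor's formula,
$$\|s-L\Pi s\|_2\le3\inf_{f\in\mathcal V}\|s-f\|_2\le C(J/D)^\alpha=o(n^{-1/2}).$$
With $W$ an independent Brownian motion, output
$$\Psi=\Pi L,\qquad \hat H(f)=\hat G(\Psi f)+\eps\|f\|_2^2,\qquad
Y(f)=n^{-1/2}\Big(\langle\zeta,\Psi f\rangle+\sqrt\eps\int f\,dW\Big).$$
By Claim 3, $Y$ is asymptotically Gaussian with mean $\langle L\Pi s,f\rangle$ and
variance $\hat H(f)/n$, and (\ref{Hbound}) holds. By (W4) we may replace $L\Pi s$ by $s$.
The bounds (\ref{Psi}) hold because $Lf$ is a polynomial on each cell, and $\Pi$ contracts
both the $L^2$ norm and the supremum norm there. \qed

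\subsection{Proofs of Theorem \ref{tauthm} and Proposition \ref{profile}}
Apply Theorem~\ref{gauss} and condition on $\Xi$. At a cost $o(1)$, we may assume that
$Y$ is exactly Gaussian.

\begin{proof}[Proof of Theorem \ref{tauthm}]
Let $\lambda=\sup_f\hat H(f)/\|f\|_2^2$. If $n/\lambda<\log n$, output $\hat m=0$.
Otherwise, use (W2) to split $Y$ into independent $Y_0$ and $Y_1$, with variances
$\hat H/(\eps n)$ and $\hat H/((1-\eps)n)$. Adding noise turns $Y_0$ into a white noise
observation of $s$ of size $\eps n/\lambda$. By (W3) it gives $\tilde s\in\Sc$ with
$\|\tilde s-s\|_\infty=o_P((\lambda/n)^{1/4})$. Put
$$\hat\sigma^2=\frac1{1-\eps}\sup_f\frac{\hat H(f)}{\int f^2\tilde s},\qquad
\hat m=\lfloor n/\hat\sigma^2\rfloor .$$
Since $c_0\le\tilde s\le M$, the integer $\hat m$ is of order $n/\lambda\ge\log n$.

Condition on $Y_0$. Adding noise to $Y_1$, we obtain
$dY'=s\,dx+\sqrt{\tilde s/\hat m}\,dW$. The process
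$(dY'+\tilde s\,dx)/\sqrt{\tilde s}$ has noise level $\hat m^{-1/2}$ and drift
$$2\sqrt s+(\sqrt s-\sqrt{\tilde s})^2/\sqrt{\tilde s}=2\sqrt s+o_P(\hat m^{-1/2}).$$
By (W4) and (W1), it yields $\hat m$ points that are asymptotically i.i.d.\ from $s$.
This defines an extractor.

It remains to bound $\hat m$. We have
$\Gamma_q(\Psi f)\le(\sigma_n^2\wedge q)\int(\Psi f)^2s$, and $s$ varies by a factor
$1+o(1)$ on each cell. By (\ref{Hbound}) and (\ref{Psi}), with probability tending to one,
$$\hat H(f)\le(1+C\eps)(\sigma_n^2\wedge q)\int f^2s\qquad\text{for all }f.$$
Then $n/\lambda\ge\log n$, because $q\le n^{1-\gamma}$. Since $\tilde s/s\to1$ uniformly,
in probability, we get $\hat m\ge(1-C\eps)n/\sigma_n^2$ with probability tending to one.
Here $C$ depends only on $c_0$, and $\eps$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{profile}]
By (\ref{viennet}) and the second bound in (\ref{Psi}), we have
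$\Gamma_q(\Psi f)\le\int f^2v$, where $v=4C_\alpha|I|^{-1}\int_Ibs$ on the cell $I$. So
$\int v\le4C_\alpha\sum_k\beta_k$. On the event (\ref{Hbound}),
$\hat H(f)\le\int f^2(2v+1)$ for all $f$. Among the functions $\hat v$ that are constant
on cells and satisfy $\hat H(f)\le\int f^2\hat v$ for all $f$, choose one whose integral
is at most twice the infimum. Then add noise to $Y$ as in (W2).
\end{proof}

\section{Appendix}
\subsection{Gaussian experiments}
The white noise experiment of size $m$ is
\begin{equation}\label{wn}
dY(x)=2\sqrt{s(x)}\,dx+m^{-1/2}dW(x),\qquad x\in[0,1].
\end{equation}
\begin{itemize}
\item[(W1)] (Nussbaum \cite{Nu96}; see also \cite[Theorem 2]{RS18}.) Consider the
densities that lie in a fixed H\"older ball of exponent in $(1/2,1]$ and exceed a fixed
positive constant. There are Markov kernels from an i.i.d.\ sample of size $m$ to
(\ref{wn}), and back, whose errors in total variation tend to zero uniformly as
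$m\to\infty$. This applies to $\Sc$ whenever $\alpha>1/2$.
\item[(W2)] Let $Y$ be Gaussian with known covariance $H$. Adding independent noise gives
any larger covariance. If $Y'$ is an independent centered copy and $0<w<1$, then
$Y+\sqrt{(1-w)/w}\,Y'$ and $Y-\sqrt{w/(1-w)}\,Y'$ are independent, with covariances $H/w$
and $H/(1-w)$.
\item[(W3)] Let $\alpha>1/2$ and $\alpha'=\alpha\wedge1$. In white noise of size $m$, with
drift $s$ or $2\sqrt s$, a regular histogram estimates the drift with uniform error
$O_P((\log m/m)^{\alpha'/(2\alpha'+1)})=o_P(m^{-1/4})$. A nearly closest point of a
countable dense subset of $\Sc$ then gives $\tilde s\in\Sc$ with
$\|\tilde s-s\|_\infty=o_P(m^{-1/4})$.
\item[(W4)] Two Gaussian laws with the same covariance, at least $vI$, and with means at
distance $d$, are within $d/\sqrt v$ in total variation.
\end{itemize}

\subsection{Covariance and concentration inequalities}
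For a stationary process with summable $\beta_k$, Viennet \cite{Vi97} gives a function
$b\ge0$ such that, for all $q$ and all bounded $f$,
\begin{equation}\label{viennet}
\int bs\le\sum_{k\ge0}\beta_k,\qquad\Gamma_q(f)\le4\int f^2bs .
\end{equation}
Let $B_l$ be independent centered vectors of a Hilbert space, with $\|B_l\|\le a$ and
$\sum_l\E\|B_l\|^2\le v$. Bernstein's inequality holds in the form (Pinelis \cite{Pi94})
\begin{equation}\label{bern}
\p\Big(\Big\|\sum_lB_l\Big\|\ge z\Big)\le2\exp\Big(-\frac{z^2}{2v+2az/3}\Big).
\end{equation}
Let $M_l$ be independent $d\times d$ matrices with $0\le M_l\le\rho I$, and let
$\bar M=\sum_l\E M_l$. For $0<\delta\le1$, with probability at least
$1-2d\,e^{-\delta^2/(3\rho)}$,
\begin{equation}\label{matrix}
-\delta(\bar M+I)\le\sum_lM_l-\bar M\le\delta(\bar M+I).
\end{equation}
This is the matrix Bernstein inequality \cite[Theorem 1.4]{Tr12}, applied after
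conjugation by $(\bar M+I)^{-1/2}$.

\subsection{Gaussianization of a sum}
\begin{lemma}\label{factory}
Fix $\gamma>0$ and $0<\eps<1/10$. Let $d,p\le n$ with $p\to\infty$. Let
$\xi_1,\dots,\xi_p$ be i.i.d.\ in $\R^d$, with mean $\mu$, covariance $\Sigma$ and
$|\xi_l-\mu|\le n^{-\gamma}$. There is a Markov kernel, not depending on their law, that
outputs a matrix $\hat G\ge\eps I$ and a vector that is asymptotically
$\mathcal N(p\mu,\hat G)$ given $\hat G$. Moreover,
$\p(\hat G\le(1+5\eps)p\Sigma+3\eps I)\to1$. Both limits are uniform in the law of $\xi_1$.
\end{lemma}

\begin{proof}
\emph{Multipliers.} Fix an integer $k>3\vee\gamma^{-1}$. Let $G$ denote an independent
standard normal variable. We construct $V>1$ and a pair $(A,Z)$, with $A\in\{1,V\}$,
$\E A\le1+\eps$ and $\E|Z|^k<\infty$, such that
\begin{equation}\label{match}
\E\,Q(Z+\sqrt{V-A}\,G)=\E\,(Q+Q')(\sqrt V\,G)
\end{equation}
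for all polynomials $Q$ of degree less than $k$.

Let $\delta=\eps/V$. With probability $1-\delta$ take $(A,Z)=(1,1)$. Otherwise take $A=V$
and draw $Z$ from a law $\nu$. Define Hermite polynomials by
$\sum_jH_j(x)t^j/j!=e^{tx-Vt^2/2}$. On this generating function, the right side of
(\ref{match}) equals $1+t$, and the case $(A,Z)=(1,1)$ gives
$$e^{t-t^2/2}=1+t+\sum_{j\ge3}h_jt^j/j!.$$
So we need $\int H_1d\nu=1$, $\int H_2d\nu=0$, and
$\int H_jd\nu=-(1-\delta)h_j/\delta$ for $3\le j<k$. After division by $V^{j/2}$, all
these values tend to zero as $V\to\infty$. Under $\nu$, give $Z/\sqrt V$ the standard
normal density plus $Q_V1_{[-1,1]}$, where $Q_V$ is a polynomial of degree less than $k$.
The total mass and the $k-1$ conditions above determine $Q_V$, and $Q_V\to0$. The density
is therefore positive for $V$ large. Fix such a $V$.

\emph{The kernel.} Let $\tilde\mu$ and $\tilde\Sigma$ be the empirical mean and covariance
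of the first $\lfloor\eps p\rfloor$ vectors, which we call the pilot. Subtract $\tilde\mu$
from the remaining $p'$ vectors, and call the results $\eta_1,\dots,\eta_{p'}$. Given the
pilot, they are i.i.d.\ with mean $\vartheta=\mu-\tilde\mu$, and
$|\eta_l|\le2n^{-\gamma}$. Also
$$p\,\E|\vartheta|^2\le Cn^{-2\gamma}\to0.$$
With independent copies $(A_l,Z_l)$ of $(A,Z)$, define
$$K_0=(1+2\eps)p'\tilde\Sigma+2\eps I,\qquad
K_l=K_{l-1}-A_l\eta_l\eta_l^{\top},\qquad Y_l=\sum_{i\le l}Z_i\eta_i,$$
and the decreasing events $E_l=\{K_l\ge\eps I\}$. On $E_{p'}$, let $Y$ be $Y_{p'}$ plus a
fresh $\mathcal N(0,K_{p'})$ vector. Otherwise let $Y=0$. Output
$$\hat G=(p/p')^2K_0\qquad\text{and}\qquad p\tilde\mu+(p/p')Y.$$

Apply (\ref{matrix}), with tolerance $1/\log n$, to the matrices
$(\xi_l-\mu)(\xi_l-\mu)^\top$ of the pilot, and then conditionally to the matrices
$A_l\eta_l\eta_l^\top$. With probability tending to one,
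$$\pm p'(\tilde\Sigma-\Sigma)\le o(1)(p'\Sigma+I),\qquad
\sum_lA_l\eta_l\eta_l^\top\le(1+\eps+o(1))p'\Sigma+o(1)I.$$
This gives the bound on $\hat G$, and $\p(E_{p'})\to1$. It remains to show that $Y$ is
asymptotically $\mathcal N(p'\vartheta,K_0)$ given the pilot.

\emph{One step.} Condition on the pilot. Let $F$ be measurable with $|F|\le1$, and put
$u(z,K)=\int F\,d\mathcal N(z,K)$. If $K\ge\eps I/2$, differentiating the Gaussian density
shows that the $j$th derivative of $u(\cdot,K)$ along a vector $\eta$ is at most
$C_{j,\eps}|\eta|^j$ in absolute value, whatever the dimension.

Let $K\ge\eps I$ and $|\eta|\le2n^{-\gamma}$. For $n$ large,
$K-V\eta\eta^\top\ge\eps I/2$. Put $w(t)=u(z+t\eta,K-V\eta\eta^\top)$. Then
\begin{align*}
\E\,u(z+Z\eta,K-A\eta\eta^\top)&=\E\,w(Z+\sqrt{V-A}\,G),\\
u(z,K)+\eta\cdot\nabla u(z,K)&=\E\,(w+w')(\sqrt V\,G).
\end{align*}
By (\ref{match}) and Taylor's formula for $w$, these two quantities differ by at most
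$C|\eta|^k$. The second is affine in $\eta$. Averaging over $\eta_l$, and expanding
$u(z+\vartheta,K)$ to first order, we obtain
\begin{equation}\label{step}
\big|\E\,u(z+Z_l\eta_l,K-A_l\eta_l\eta_l^\top)-u(z+\vartheta,K)\big|
\le C(n^{-k\gamma}+|\vartheta|^2).
\end{equation}

\emph{Summation.} Let $u_l=\E[1_{E_l}\,u(Y_l+(p'-l)\vartheta,K_l)]$. Apply (\ref{step}) on
$E_{l-1}$, given the first $l-1$ steps, with $z=Y_{l-1}+(p'-l)\vartheta$ and $K=K_{l-1}$.
This gives
$$|u_l-u_{l-1}|\le C(n^{-k\gamma}+|\vartheta|^2)+\p(E_{l-1}\setminus E_l).$$
Now $u_0=\int F\,d\mathcal N(p'\vartheta,K_0)$ and $|u_{p'}-\E F(Y)|\le\p(E_{p'}^c)$. The
conditional total variation distance is therefore at most
$$Cp\,(n^{-k\gamma}+|\vartheta|^2)+2\,\p(E_{p'}^c\mid\text{pilot}),$$
and its expectation tends to zero.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{An84} D.~W.~K. Andrews. Non-strong mixing autoregressive processes.
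\emph{J. Appl. Probab.} 21, 1984.
\bibitem{AJ17} N.~Asin and J.~Johannes. Adaptive non-parametric estimation in the presence
of dependence. arXiv:1602.00531.
\bibitem{Be79} H.~C.~P. Berbee. \emph{Random walks with stationary increments and renewal
theory}. Mathematisch Centrum, Amsterdam, 1979.
\bibitem{BK17} K.~Bertin and N.~Klutchnikoff. Pointwise adaptive estimation of the marginal
density of a weakly dependent process. arXiv:1604.00039.
\bibitem{BM97} L.~Birg\'e and P.~Massart. From model selection to adaptive estimation. In
\emph{Festschrift for Lucien Le Cam}. Springer, 1997.
\bibitem{Bo82} E.~Bolthausen. Exact convergence rates in some martingale central limit
theorems. \emph{Ann. Probab.} 10, 1982.
\bibitem{BZ98} L.~D. Brown and C.-H. Zhang. Asymptotic nonequivalence of nonparametric
experiments when the smoothness index is $1/2$. \emph{Ann. Statist.} 26, 1998.
\bibitem{CM02} F.~Comte and F.~Merlev\`ede. Adaptive estimation of the stationary density
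of discrete and continuous time mixing processes. \emph{ESAIM Probab. Statist.} 6, 2002.
\bibitem{DR06} A.~Dalalyan and M.~Rei\ss. Asymptotic statistical equivalence for scalar
ergodic diffusions. \emph{Probab. Theory Related Fields} 134, 2006.
\bibitem{DP05} J.~Dedecker and C.~Prieur. New dependence coefficients. Examples and
applications to statistics. \emph{Probab. Theory Related Fields} 132, 2005.
\bibitem{GW10} I.~Gannaz and O.~Wintenberger. Adaptive density estimation under weak
dependence. \emph{ESAIM Probab. Statist.} 14, 2010.
\bibitem{GNZ10} G.~K. Golubev, M.~Nussbaum and H.~H. Zhou. Asymptotic equivalence of
spectral density estimation and Gaussian white noise. \emph{Ann. Statist.} 38, 2010.
\bibitem{GN06} I.~Grama and M.~H. Neumann. Asymptotic equivalence of nonparametric
autoregression and nonparametric regression. \emph{Ann. Statist.} 34, 2006.
\bibitem{GW95} P.~E. Greenwood and W.~Wefelmeyer. Efficiency of empirical estimators for
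Markov chains. \emph{Ann. Statist.} 23, 1995.
\bibitem{IT03} P.~Indyk and N.~Thaper. Fast image retrieval via embeddings. \emph{Workshop
on Statistical and Computational Theories of Vision}, 2003.
\bibitem{Le09} M.~Lerasle. Adaptive density estimation of stationary $\beta$-mixing and
$\tau$-mixing processes. \emph{Math. Methods Statist.} 18, 2009.
\bibitem{Le11} M.~Lerasle. Optimal model selection for density estimation of stationary
data under various mixing conditions. \emph{Ann. Statist.} 39, 2011.
\bibitem{LBP24} M.~Lou, G.~Bresler and A.~Pananjady. Computationally efficient reductions
between some statistical models. arXiv:2402.07717.
\bibitem{Ma93} E.~Mammen. Bootstrap and wild bootstrap for high dimensional linear models.
\emph{Ann. Statist.} 21, 1993.
\bibitem{Nu96} M.~Nussbaum. Asymptotic equivalence of density estimation and Gaussian white
noise. \emph{Ann. Statist.} 24, 1996.
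\bibitem{Pi94} I.~Pinelis. Optimum bounds for the distributions of martingales in Banach
spaces. \emph{Ann. Probab.} 22, 1994.
\bibitem{RS18} K.~Ray and J.~Schmidt-Hieber. The Le Cam distance between density
estimation, Poisson processes and Gaussian white noise. \emph{Math. Stat. Learn.} 1, 2018.
arXiv:1608.01824.
\bibitem{Tr12} J.~A. Tropp. User-friendly tail bounds for sums of random matrices.
\emph{Found. Comput. Math.} 12, 2012.
\bibitem{Vi97} G.~Viennet. Inequalities for absolutely regular sequences: application to
density estimation. \emph{Probab. Theory Related Fields} 107, 1997.
\end{thebibliography}
\end{document}
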